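# Sharp bounds for spherical harmonic projections without wave packets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of the sharp $L^p$–$L^q$ estimates of Kwon and Lee for the spherical harmonic projections, in their full range and with their Lorentz endpoints. The known proof rests on the variable coefficient form of Tao's bilinear restriction theorem. We prove the required bilinear estimate directly, by a $TT^*$ argument and one application of Hörmander's $L^2$ lemma. No restriction theorem or Carleson–Sjölin type estimate is assumed.

## 1. Introduction

Let $d\ge2$ and $m=d-1$. Let $H_n$ be the orthogonal projection onto the spherical harmonics of degree $n\ge1$ on $\mathbb S^d$, and let $\|H_n\|_{p,q}$ be its $L^p\to L^q$ norm. For $1\le p\le q\le\infty$ put $(a,b)=(1/p,1/q)$ and
$$\gamma=\max\Big\{\tfrac m2(a-b),\ \ d(a-b)-1,\ \ \tfrac m2-db,\ \ da-\tfrac{d+1}2\Big\}.$$
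Put $q_0=2+4/d$ and $a_*=\frac{d+1}{2d}$, and define the points
$$R=(a_*,0),\quad S=\Big(a_*,\tfrac{m^2}{2d(d+1)}\Big),\quad \mathcal Q=\Big(\tfrac{d^2+d-4}{2m(d+2)},\tfrac1{q_0}\Big),\quad \mathcal U=\Big(\tfrac1{q_0},\tfrac1{q_0}\Big),\quad \mathcal C=\big(\tfrac12,\tfrac12\big).$$
The dual of a point is $(a,b)'=(1-b,1-a)$. Square brackets denote convex hulls.

**Theorem 1** (Kwon–Lee [KL]). *The following hold with constants independent of $n$.*

**(i)** *We have $\|H_n\|_{p,q}\lesssim n^\gamma$ if $(a,b)$ lies neither in $([\mathcal Q,\mathcal U,\mathcal C]\cup[\mathcal Q',\mathcal U',\mathcal C])\setminus\{\mathcal C\}$ nor in $[S,R]\cup[S',R']$.*

**(ii)** *At $S$ and $S'$, $\|H_nf\|_{q,\infty}\lesssim n^{1-\frac2{d+1}}\|f\|_{p,1}$. On $(S',R']$, $\|H_nf\|_{q,\infty}\lesssim n^{\frac dp-\frac{d+1}2}\|f\|_p$.*

**(iii)** *For all $p\le q$, $\|H_n\|_{p,q}\gtrsim n^\gamma$. On $[S,R]\cup[S',R']$ the ratio $\|H_n\|_{p,q}/n^\gamma$ is unbounded.*

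### Previous work

Sogge [So1] treated the cases $p=2$ and $q=2$, and a wider range when $d=2$. Huang–Sogge [HS] and Ren [R] obtained further off-diagonal estimates.

Kwon and Lee reduce (i) and (ii) to a lossless estimate for elliptic oscillatory integral operators in the range $q>q_0$. For $d\ge3$ that estimate carries the difficulty. It is assembled from three ingredients:

- Lee's bilinear theorem [L], proved, following Wolff [W] and Tao [T], by wave packets, induction on scales and an incidence count for tubes;
- an $\varepsilon$-removal argument of Blair and Sogge [BS];
- a Whitney decomposition with almost orthogonality, as in [TVV].

Larger ranges for such operators are known through polynomial partitioning or decoupling [GHI, DGGZ, GWX]. A proof of the Euclidean local smoothing conjecture has also been announced (see [Wa, §1.1]). We use none of these results and do not pursue the larger ranges.

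### What is new

We prove all of Theorem 1 without any of the three ingredients above.

1. **A direct bilinear estimate (Section 2).** In a $TT^*$ argument, the interaction of distant cubes is a quadrilinear form. After its variables are regrouped, it becomes a nondegenerate $L^2$ oscillatory integral. This replaces the wave packets, the induction and the incidence count. There is no $\varepsilon$-loss, and the argument even gives the weak-type endpoint of Tao's theorem. To my knowledge this argument is new.
2. **No almost orthogonality (Section 3).** The passage to linear estimates uses a lossless pointwise inequality.
3. **Short lower bounds (Section 5).** Bernstein's inequality replaces the transplantation to Bochner–Riesz operators in [KL], and gives a logarithmic rate in (iii).

The near/far splitting goes back to Tomas [To]. The exponent in Lemma 2 and the geometric condition (3) have counterparts in the wave packet arguments of [T, L]. The pointwise inequality is a variant of the broad–narrow idea of [BG], and parabolic rescaling is as in [TVV]. The decomposition on the sphere follows the classical outline of [CS, So1, KL], and the endpoint summation is Bourgain's [B]. Hörmander's lemma is applied to a different bilinear problem in [GZZ].

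### Tools

Besides classical formulas for the kernel of $H_n$, we use the following textbook facts.

**(A) Stationary phase** [So2, §1.1]. Let $\chi\in C_c^\infty(\mathbb R^m)$, let $h(z,\eta)$ be real and smooth, and put $J=\int e^{i\lambda h(z,\eta)}\chi(\eta)\,d\eta$.

- If $|\nabla_\eta h|\gtrsim1$ on $\operatorname{supp}\chi$, then $|J|\lesssim(1+\lambda)^{-2d}$.
- If $\partial_\eta^2h$ is definite on a ball containing $\operatorname{supp}\chi$, and $h(z,\cdot)$ has a critical point $\eta(z)$ inside that ball, then $J=\lambda^{-m/2}e^{i\lambda h(z,\eta(z))}A_\lambda(z)$. Here $A_\lambda$ and its derivatives are bounded on compact sets, uniformly in $\lambda>0$.

**(B) Hörmander's $L^2$ lemma** [H; St, Ch. IX, §1]. Let $A\in C_c^\infty(\mathbb R^k\times\mathbb R^k)$, and let $\Psi$ be real and smooth with $|\det\partial_X\partial_Y\Psi|\gtrsim1$ on $\operatorname{supp}A$. Then the operator with kernel $e^{i\lambda\Psi(X,Y)}A(X,Y)$ has norm $O(\lambda^{-k/2})$ on $L^2(\mathbb R^k)$.

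The constants in (A) and (B) depend only on the supports, the nondegeneracy bounds and finitely many derivatives.

**(C) Interpolation** [SW, Ch. V]. We use the Riesz–Thorin and Marcinkiewicz theorems. By the latter, restricted weak type bounds at two points with $b\le a$ give strong bounds on the open segment between them, provided it is neither horizontal nor vertical. Also, $L^{q,\infty}$ is normable for $q>1$, and a bound from $L^{p,1}$ into a normed space can be tested on indicator functions.

## 2. The bilinear estimate

Write $x=(x',t)$ and $y=(y',s)$ for points of $\mathbb R^m\times\mathbb R$. Let $\Omega=\mathbb R^m\times[-3,3]$ and $\mathbb D=\{\xi\in\mathbb R^m:|\xi|\le50\}$. For $\lambda>0$ consider
$$Tf(x)=\int e^{i\lambda\phi(x,\xi)}f(\xi)\,d\xi,$$
where the phase is real and smooth and
$$\phi=\phi_0+\mathcal E,\qquad \phi_0(x,\xi)=x'\cdot\xi+\tfrac t2|\xi|^2,\qquad \|\mathcal E\|_{C^M(\mathbb R^d\times\mathbb D)}\le\epsilon. \tag{1}$$
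Here $M$ is large and $\epsilon$ is small, depending only on $d$. All estimates are uniform in $\phi$ and in $\lambda>0$.

Let $\zeta_1,\zeta_2\in\mathbb R^m$ satisfy $|\zeta_i|\le42$ and $|\zeta_1-\zeta_2|\ge10$. Let $\chi_i\ge0$ be translates of a fixed bump function, equal to $1$ on $B(\zeta_i,1)$ and supported in $B(\zeta_i,2)$. The operator $K_i=T\chi_iT^*$ has kernel
$$K_i(x,y)=\int e^{i\lambda(\phi(x,\eta)-\phi(y,\eta))}\chi_i(\eta)\,d\eta .$$
Define the cones $\Gamma_i(k)=\{(x',t):|x'+t\zeta_i|\le k|t|\}$. Then
$$|K_i(x,y)|\lesssim(1+\lambda|x-y|)^{-2d}\qquad\text{if }x-y\notin\Gamma_i(3). \tag{2}$$
Indeed, let $z=(x-y)/|x-y|$. The phase divided by $|x-y|$ equals $\phi_0(z,\eta)+O(\epsilon)$ in $C^{M-1}(\mathbb D)$. On $\operatorname{supp}\chi_i$ we have $|\nabla_\eta\phi_0(z,\eta)|\ge|z'+z_d\zeta_i|-2|z_d|\gtrsim1$, so (A) applies.

The next lemma is the heart of the proof.

**Lemma 2.** *Let $u=Tf$, where $f$ is supported in $B(\zeta_1,1)$ and $\|f\|_2\le1$. Let $F,G\in L^2(\Omega)$ be supported in cubes of side $r$ whose distance is between $r$ and $4\sqrt d\,r$. Then*
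$$|\langle K_2(uF),uG\rangle|\lesssim\lambda^{-d}(\lambda r)^{-\frac{d-2}2}\|F\|_2\|G\|_2 .$$

*Proof.* The constant to be obtained equals $r^d(\lambda r)^{-(3d-2)/2}$.

*Reduction to $r=1$.* Let $\vartheta$ be smooth on $\mathbb R^d\setminus\{0\}$, homogeneous of degree zero, equal to $1$ on $\Gamma_2(3)$ and supported in $\Gamma_2(4)$. By (2) and $|u|\lesssim1$, the kernel $(1-\vartheta(x-y))K_2(x,y)$ contributes at most a constant times $r^d(1+\lambda r)^{-2d}\|F\|_2\|G\|_2$. This is acceptable.

The remaining part vanishes unless $r\lesssim|t-s|\le6$. Choose $x_0$ in one of the cubes and replace $x,y$ by $x_0+rx$, $x_0+ry$. Absorb $e^{i\lambda\phi(x_0,\xi)}$ into $f$. Then $\lambda$ becomes $\lambda r$, the bound acquires the factor $r^d$, and the phase becomes
$$r^{-1}\big(\phi(x_0+rx,\xi)-\phi(x_0,\xi)\big).$$
Since $r\lesssim1$, this is $\phi_0+O(\epsilon)$ in $C^{M-1}$ for bounded $x$.

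We may therefore assume $r=1$. After inserting a smooth cutoff, $(x,y)$ ranges over a bounded set on which $x-y\in\Gamma_2(4)$ and $|t-s|\sim1$. We must obtain the constant $\lambda^{-(3d-2)/2}$.

*Stationary phase.* For $\phi=\phi_0$, the phase defining $K_2$ has Hessian $(t-s)I$. Its critical point and critical value are
$$\eta=-\frac{x'-y'}{t-s},\qquad \psi_0(x,y)=-\frac{|x'-y'|^2}{2(t-s)},$$
and $|\eta-\zeta_2|\le4$. For general $\phi$, the implicit function theorem and (A) show that our kernel has the form
$$\lambda^{-m/2}e^{i\lambda\psi(x,y)}A_\lambda(x,y).$$
Here $A_\lambda=O(1)$ and $\psi=\psi_0+O(\epsilon)$, with as many derivatives as (B) requires if $M$ is large.

*Regrouping.* Expand $u(y)$ with frequency variable $\xi$, and $\overline{u(x)}$ with frequency variable $\omega$. Now group $x$ with $\xi$, and $y$ with $\omega$. The form becomes
$$\lambda^{-m/2}\iint e^{i\lambda\Psi}A_\lambda(x,y)\chi_1(\xi)\chi_1(\omega)\ \big[\overline{G(x)}f(\xi)\big]\,\big[F(y)\overline{f(\omega)}\big]\ d(x,\xi)\,d(y,\omega),$$
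where
$$\Psi=\psi(x,y)+\phi(y,\xi)-\phi(x,\omega).$$
The bracketed functions have norms at most $\|G\|_2$ and $\|F\|_2$ in $L^2(\mathbb R^{2d-1})$. If the mixed Hessian $\partial_{(x,\xi)}\partial_{(y,\omega)}\Psi$ is uniformly invertible, (B) gives the constant
$$\lambda^{-m/2}\lambda^{-(2d-1)/2}=\lambda^{-(3d-2)/2},$$
as required.

*Nondegeneracy.* By compactness and the smallness of $\epsilon$, it suffices to check invertibility for $\phi=\phi_0$. Using $y'=x'+(t-s)\eta$, we find
$$\nabla_{(x',t,\xi)}\Psi=\Big(\eta-\omega,\ \ \tfrac12(|\eta|^2-|\omega|^2),\ \ x'+(t-s)\eta+s\xi\Big).$$
Fix $(x,\xi)$ and use $(\eta,s,\omega)$ as coordinates in place of $(y,\omega)$. A vector $(\dot\eta,\dot s,\dot\omega)$ in the kernel of the differential of this map satisfies
$$\dot\omega=\dot\eta,\qquad(\eta-\omega)\cdot\dot\eta=0,\qquad(t-s)\dot\eta=\dot s\,(\eta-\xi).$$
Hence $\dot s\,(\eta-\xi)\cdot(\eta-\omega)=0$. But $\xi,\omega\in B(\zeta_1,2)$ and $|\eta-\zeta_2|\le4$, so
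$$(\eta-\xi)\cdot(\eta-\omega)=\Big|\eta-\frac{\xi+\omega}2\Big|^2-\Big|\frac{\xi-\omega}2\Big|^2\ge4^2-2^2>0. \tag{3}$$
Thus $\dot s=0$, and then $\dot\eta=\dot\omega=0$. ∎

**Proposition 3.** *Let $f$ and $g$ be supported in $B(\zeta_1,1)$ and $B(\zeta_2,1)$ respectively. For $q_0\le q<\infty$,*
$$\big\|\min(|Tf|,|Tg|)\big\|_{L^{q,\infty}(\Omega)}\lesssim\lambda^{-d/q}\max(\|f\|_2,\|g\|_2).$$

*Proof.* Assume $\|f\|_2,\|g\|_2\le1$, and put $u=Tf$, $v=Tg$. Since $|u|,|v|\lesssim1$, it suffices to treat $q=q_0$.

*The case $d=2$.* The product $uv$ is the image of $f\otimes g$ under the operator with kernel $e^{i\lambda(\phi(x,\xi)+\phi(x,\eta))}\sqrt{\chi_1(\xi)\chi_2(\eta)}$. This operator times its adjoint has kernel $K_1(x,y)K_2(x,y)$. The cones $\Gamma_1(3)$ and $\Gamma_2(3)$ meet only at $0$, so (2) always applies to one factor. Schur's test gives $\|uv\|_2\lesssim\lambda^{-1}$, which suffices because $q_0=4$.

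*The case $d\ge3$.* By symmetry, it suffices to prove $|X|\lesssim\lambda^{-d}\alpha^{-q_0}$ for every $\alpha>0$ and every bounded measurable set $X\subset\Omega$ on which $\alpha<|u|\le|v|$. Put $I=\int_X|uv|$, so that
$$\alpha^2|X|\le\int_X|u|^2\le I. \tag{4}$$
Choose $W$ with $|W|=1_X$ and $I=\int uW\bar v=\langle T^*(uW),g\rangle$. By Cauchy–Schwarz,
$$I^2\le\langle K_2(uW),uW\rangle .$$

Let $L>0$, and take nested grids of cubes of sides $r=2^kL/\lambda$, $k\ge0$. Partition $\mathbb R^d\times\mathbb R^d$ into products $B\times B'$ of two kinds:

- *near pairs*, which are equal or touching cubes of side $L/\lambda$;
- *far pairs*, which are non-touching cubes of the same side whose parents touch.

Each cube has $O(1)$ partners.

For fixed $t=s$, (2) and Schur's test show that the kernel $K_2$ defines an operator of norm $O(\lambda^{-m})$ on $L^2(\mathbb R^m)$. By Minkowski's inequality and Cauchy–Schwarz in $t$,
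$$\|\chi_2^{1/2}T^*F\|_2^2\lesssim\lambda^{-m}\,(L/\lambda)\,\|F\|_2^2$$
whenever $F$ is supported in a cube of side $L/\lambda$. So the near pairs contribute at most a constant times $\lambda^{-d}L\int_X|u|^2\le\lambda^{-d}LI$.

By Lemma 2, the far pairs of side $2^kL/\lambda$ contribute at most a constant times $\lambda^{-d}(2^kL)^{-(d-2)/2}|X|$. Since $d\ge3$, we can sum in $k$ and get
$$I^2\lesssim\lambda^{-d}\Big(LI+L^{-\frac{d-2}2}|X|\Big). \tag{5}$$
Insert $|X|\le\alpha^{-2}I$ and take $L=\alpha^{-4/d}$. Then $I\lesssim\lambda^{-d}\alpha^{-4/d}$, and (4) gives $|X|\lesssim\lambda^{-d}\alpha^{-2-4/d}$. ∎

**Remark.** Inequality (5) used only that $|u|\le|v|$ on $X$. Split an arbitrary bounded $X\subset\Omega$ according to which of $|u|,|v|$ is larger, and take $L=(\lambda^d|X|)^{2/(d+2)}$. This gives $\int_X|uv|\lesssim\lambda^{-d}L$, that is,
$$\|Tf\,Tg\|_{L^{q_0/2,\infty}(\Omega)}\lesssim\lambda^{-2d/q_0}\|f\|_2\|g\|_2 .$$
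For $\phi=\phi_0$, rescaling and letting $\lambda\to\infty$ gives Tao's bilinear theorem for the paraboloid, with a weak-type bound at the endpoint.

## 3. The linear estimate

Let $\sigma_0\subset\mathbb R^m$ be the cube of diameter $1$ centred at $0$. From now on we increase $M$ by $2$ and decrease $\epsilon$ by a constant factor in (1).

**Proposition 4.** *Suppose that*
$$q\ge q_0,\qquad\frac{2d}m<q<\frac{2(d+1)}m,\qquad\frac{d+1}q\le\frac m{p'}. \tag{6}$$
*If $|f|\le1_E$ with $E\subset\sigma_0$, then $\|Tf\|_{L^{q,\infty}(\Omega)}\lesssim\lambda^{-d/q}|E|^{1/p}$.*

*Proof.* Consider the dyadic subcubes of $\sigma_0$ of diameter $\delta=2^{-j}$, $j\ge1$. Write $\sigma\sim\tau$ if the distance between the centres of two such cubes lies in $[10\delta,42\delta]$. Put $f_\sigma=f1_\sigma$ and
$$B_j=\max_{\sigma\sim\tau}\ \min(|Tf_\sigma|,|Tf_\tau|),$$
with $B_j=0$ if there are no such pairs.

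*A pointwise inequality.* We claim that
$$|Tf(x)|\lesssim\sum_{j\ge1}B_j(x). \tag{7}$$
Fix $x$ and set $\Sigma_0=\sigma_0$. Given $\Sigma_{j-1}$, divide it into dyadic cubes of diameter $\delta=2^{-j}$, and let $\tau$ be one that maximizes $|Tf_\tau(x)|$. Let $\Sigma_j$ be the union of those cubes whose centres are within $10\delta$ of the centre of $\tau$.

Then $\operatorname{diam}\Sigma_j\le21\cdot2^{-j}$ for all $j$. So $\Sigma_{j-1}\setminus\Sigma_j$ consists of $O(1)$ cubes $\sigma$, each with $\sigma\sim\tau$. By the choice of $\tau$, each has $|Tf_\sigma(x)|\le B_j(x)$. Since $T(f1_{\Sigma_j})(x)\to0$, summing over $j$ proves (7).

*Rescaling.* Let $\sigma\sim\tau$, and let $c$ be the centre of $\sigma$. Put $w=\delta^{-1}\nabla_\xi\phi(x,c)$. For $\xi\in\mathbb D$, Taylor's formula gives
$$\frac{\phi(x,c+\delta\xi)-\phi(x,c)}{\delta^2}=w\cdot\xi+\frac t2|\xi|^2+\int_0^1(1-\mu)\,\big\langle\partial_\xi^2\mathcal E(x,c+\mu\delta\xi)\,\xi,\xi\big\rangle\,d\mu .$$
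The map $x\mapsto(\delta w,t)=(x'+tc+\nabla_\xi\mathcal E(x,c),t)$ is a small perturbation of a shear. It is therefore a diffeomorphism of $\mathbb R^d$ that preserves $\Omega$, and its inverse has bounded derivatives of orders $1,\dots,M-1$.

In the variables $(w,t,\xi)$, the right side above is thus $\phi_0+O(\epsilon)$ in $C^{M-2}$. Also $dx\sim\delta^m\,dw\,dt$. Proposition 3, with parameter $\lambda\delta^2$, gives
$$\big\|\min(|Tf_\sigma|,|Tf_\tau|)\big\|_{q,\infty}^q\lesssim\delta^m(\lambda\delta^2)^{-d}\,\delta^{mq/2}\big(\|f_\sigma\|_2^q+\|f_\tau\|_2^q\big).$$

*Summation.* Each cube has $O(1)$ partners, and $\|f_\sigma\|_2^2\le|E\cap\sigma|$. Adding the measures of the level sets, we get
$$\|B_j\|_{q,\infty}^q\lesssim\lambda^{-d}\,\delta^{\frac{mq}2-d-1}\,|E|\,\min(|E|,\delta^m)^{\frac q2-1}.$$
For $\delta^m\ge|E|$ the exponent of $\delta$ is $\frac{mq}2-d-1<0$. For $\delta^m\le|E|$ it is $mq-2d>0$. So the bounds decay geometrically away from $\delta^m=|E|$, and (7) gives
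$$\|Tf\|_{q,\infty}\lesssim\lambda^{-d/q}|E|^{1-\frac{d+1}{mq}}\le\lambda^{-d/q}|E|^{1/p}.\qquad∎$$

## 4. The sphere

Let $\theta(x,y)$ be the geodesic distance on $\mathbb S^d$.

**Lemma 5.** *Let $0<\rho\le1$ and $N>0$, let $A$ be smooth and supported in $[\frac12,2]$, and put*
$$\mathcal Af(x)=\int_{\mathbb S^d}e^{\pm iN\theta(x,y)}A\big(\theta(x,y)/\rho\big)f(y)\,dy .$$
*If $p\le q$ satisfy (6) and $|f|\le1_E$, then*
$$\|\mathcal Af\|_{q,\infty}\lesssim N^{-d/q}\rho^{d/p'}|E|^{1/p}.$$
*The constant depends on $A$ only through finitely many derivatives.*

*Proof.* By conjugation we may take the plus sign. Let $\kappa>0$ be a small constant depending only on $d$. Partition the sphere into sets of diameter at most $\kappa^3\rho$ whose $2\rho$-neighbourhoods have bounded overlap. Since $p\le q$, we may assume that $E$ lies in one of them.

Using the exponential map at a point of that set, put
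$$D(X,Y)=\rho^{-1}\theta(\exp\rho X,\exp\rho Y),\qquad X=r\mathbf v,\quad|\mathbf v|=1 .$$
Only $|Y|\le\kappa^3$ and $\frac13\le r\le\frac52$ matter. On the larger region $|Y|\le\frac1{10}$, $\frac14\le r\le3$, the derivatives of $D$ are bounded uniformly in $\rho$. Indeed, $D=\frac2\rho\arcsin\frac{\rho\Delta}2$, and the rescaled chord length $\Delta=|\exp\rho X-\exp\rho Y|/\rho$ is smooth up to $\rho=0$.

Expanding the law of cosines
$$\cos\rho D=\cos\rho r\,\cos\rho|Y|+\sin\rho r\,\frac{\sin\rho|Y|}{|Y|}\,\mathbf v\cdot Y$$
at $Y=0$ gives
$$D=r-\mathbf v\cdot Y+\frac t2\big(|Y|^2-(\mathbf v\cdot Y)^2\big)+O(|Y|^3),\qquad t=\rho\cot\rho r .$$
Here $dt/dr\sim-1$, so $t$ can replace $r$ as a coordinate, uniformly in $\rho$. Moreover $|t|\le3$ when $\frac13\le r\le\frac52$.

Split the directions $\mathbf v$ into finitely many caps and rotate. We may then write
$$\mathbf v=\big(-\kappa x',\sqrt{1-\kappa^2|x'|^2}\big),\qquad Y=(\kappa\xi,\kappa^3s),$$
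with $|x'|\le1$, $|s|\le1$ and $\xi\in\sigma_0$. With $x=(x',t)$, the expansion becomes
$$D=r+\kappa^2\big(\phi_0(x,\xi)+\mathcal E_s(x,\xi)\big).$$
Here $\mathcal E_s=O(\kappa)$ in $C^M$ on the region $|x'|\le2$, $\frac14\le r\le3$, $\xi\in\mathbb D$, uniformly in $s$ and $\rho$. Multiply $\mathcal E_s$ by a cutoff in $x$ that is supported in this region and equals $1$ where $|x'|\le1$ and $\frac13\le r\le\frac52$. For small $\kappa$, the resulting phase satisfies (1).

To remove the amplitude, expand it on $\sigma_0$ in a Fourier series:
$$A(D)=\sum_kc_k(x,s)e^{ik\cdot\xi},\qquad\sum_k\sup|c_k|\lesssim1 .$$
The two surface measures are comparable to $\rho^d\,dx$ and $\rho^d\,d\xi\,ds$, and we absorb the bounded density of the second into $f$. Apply Proposition 4 with $\lambda=\kappa^2N\rho$ to each slice $E_s\subset\sigma_0$. By the inequalities of Minkowski and Hölder,
$$\|\mathcal Af\|_{q,\infty}\lesssim\rho^{d+d/q}(N\rho)^{-d/q}\int_{-1}^1|E_s|^{1/p}\,ds\lesssim N^{-d/q}\rho^{d}\,(\rho^{-d}|E|)^{1/p}.\qquad∎$$

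### The kernel of $H_n$

The kernel of $H_n$ is $Z(\theta(x,y))$, where $Z$ is a Gegenbauer polynomial in $\cos\theta$. It satisfies
$$|Z|\le Z(0)\sim n^m,\qquad Z(\pi-\theta)=(-1)^nZ(\theta);$$
see [SW, Ch. IV]. With $\nu=m/2$ and $N=n+\nu$, the Dirichlet–Mehler formula [DLMF, 18.10.1] reads
$$Z(\theta)=c_d\,Z(0)\,(\sin\theta)^{1-2\nu}\int_{-\theta}^\theta e^{iN\varphi}(\cos\varphi-\cos\theta)^{\nu-1}\,d\varphi,\qquad c_d>0 .$$

Separate the two endpoints by a partition of unity that is symmetric under $\varphi\mapsto-\varphi$. Substitute $\varphi=\theta(1-w)$, so that $\cos\varphi-\cos\theta=2\sin\frac{\theta w}2\sin\frac{\theta(2-w)}2$. For $0<\theta\le2$ we obtain
$$Z(\theta)=Z(0)\operatorname{Re}\Big(e^{iN\theta}\int_0^\infty e^{-iN\theta w}w^{\nu-1}h(\theta,w)\,dw\Big).$$
Here $h$ is independent of $n$, smooth and compactly supported on $[0,2]\times[0,\infty)$, and $h(\theta,0)>0$.

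By the standard endpoint expansion of a Fourier integral, the last integral equals
$$(N\theta)^{-\nu}\big(\Gamma(\nu)e^{-i\pi\nu/2}h(\theta,0)+O((N\theta)^{-1})\big)$$
for $N\theta\gtrsim1$. Applying $\theta\partial_\theta$ to it and integrating by parts gives an integral of the same form, with $h$ replaced by $(\theta\partial_\theta-w\partial_w-\nu)h$. Hence, for $1/n\lesssim\theta\le2$,
$$Z(\theta)=(n/\theta)^{m/2}\operatorname{Re}\big(e^{iN\theta}A_n(\theta)\big),\qquad|(\theta\partial_\theta)^kA_n|\lesssim_k1, \tag{8}$$
and
$$A_n(\theta)=c_n(\theta)e^{-i\pi m/4}+O((n\theta)^{-1}),\qquad c_n(\theta)\sim1. \tag{9}$$

## 5. Proof of Theorem 1

### Dyadic pieces

Choose a smooth function $\beta$ on $[0,\infty)$ that equals $1$ on $[0,1]$, vanishes on $[2,\infty)$, and satisfies $\beta(\theta)+\beta(\pi-\theta)=1$ on $[0,\pi]$. By the parity of $Z$, upper bounds for the operator with kernel $\beta Z$ imply the same bounds for $H_n$.

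Write that operator as $\sum_\rho P_\rho$, over dyadic $\rho\in[\rho_0,1]$ with $\rho_0\sim1/n$. The kernel of $P_{\rho_0}$ is $\beta(\theta/\rho_0)Z(\theta)$. For $\rho>\rho_0$, the kernel of $P_\rho$ is $(\beta(\theta/\rho)-\beta(2\theta/\rho))Z(\theta)$.

Let $\ell$ be the line $(d+1)b=m(1-a)$. It passes through $\mathcal Q$, $S$ and $V=(1,0)$, in that order. We claim that
$$\|P_\rho\|_{p,q}\lesssim n^{\frac m2-db}\rho^{d(a_*-a)} \tag{10}$$
throughout the region
$$\mathcal D=\{(a,b):\ 0\le b\le a,\ \ (d+1)b\le m(1-a),\ \ b<1/q_0\}.$$

For $\rho=\rho_0$, this is Young's inequality together with $|Z|\lesssim n^m$, and it holds for all $p\le q$.

Let $\rho>\rho_0$. When $b=0$, (10) follows from the size bound in (8). For every $q$ slightly larger than $q_0$, (8) and Lemma 5 give the restricted weak type form of (10) at both ends of the segment $\mathcal D\cap\{b=1/q\}$. Apply Marcinkiewicz interpolation along the two slanted sides of $\mathcal D$, and then Riesz–Thorin. This proves (10).

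Summing the geometric series, we obtain on $\mathcal D$
$$\|H_n\|_{p,q}\lesssim\begin{cases}n^{\frac m2-db},&a<a_*,\\ n^{d(a-b)-1},&a>a_*.\end{cases} \tag{11}$$

### Proof of (ii)

Let $|f|\le1_E$. If $(a_*,b)\in(S,R]$, use (10) at $(a_*\pm\tau,b)$ for a small $\tau>0$:
$$\|P_\rho f\|_q\lesssim n^{\frac m2-db}|E|^{a_*}\min_\pm\big(|E|\rho^{-d}\big)^{\pm\tau}.$$
The minima have bounded sum over dyadic $\rho$. So $H_n$ maps $L^{p,1}$ to $L^q$ with norm $O(n^{m/2-db})$. The dual statement is the assertion on $(S',R']$.

If $(a_*,b)=S$, use instead the two points of $\ell$ with $a=a_*\pm\tau$. For $|g|\le1_G$, (10) gives
$$|\langle P_\rho f,g\rangle|\lesssim n^{\frac m2-db}|E|^{a_*}|G|^{1-b}\min_\pm\big(\Lambda\rho^{-d}\big)^{\pm\tau},\qquad\Lambda=|E|\,(n^d|G|)^{\frac m{d+1}} .$$
Again the minima have bounded sum. Since $\frac m2-db=1-\frac2{d+1}$ at $S$, this is the assertion at $S$. Duality gives it at $S'$.

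### Proof of (i)

Estimate (11) and its dual prove (i) on $\mathcal D\cup\mathcal D'$. Apart from the excluded triangles, the rest of $\{0\le b\le a\le1\}$ is covered by $[S,V,S']$ and $[\mathcal C,\mathcal Q,S,S',\mathcal Q']$.

By (ii) and Marcinkiewicz interpolation, $\|H_n\|_{p,q}\lesssim n^{m/(d+1)}$ on $(S,S')$. On this segment $a-b=\frac2{d+1}$, so
$$\tfrac m{d+1}=d(a-b)-1=\tfrac m2(a-b).$$

The bound $n^{d(a-b)-1}$ now holds on $(S,V]$, $(S',V]$ and $(S,S')$. By Riesz–Thorin it holds on $[S,V,S']\setminus\{S,S'\}$.

On $\ell$ we have $\frac m2-db=\frac m2(a-b)$. So the bound $n^{\frac m2(a-b)}$ holds on $(\mathcal Q,S)$, $(S,S')$ and $(S',\mathcal Q')$. It also holds at $\mathcal C$, since $\|H_n\|_{2,2}=1$. By Riesz–Thorin it holds on the convex hull of these sets. This hull is $[\mathcal C,\mathcal Q,S,S',\mathcal Q']$ with $S$, $S'$, $[\mathcal Q,\mathcal C)$ and $[\mathcal Q',\mathcal C)$ removed. All the removed points are excluded in (i), so (i) is proved.

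### Proof of (iii)

We may assume that $n$ is large. The harmonic $(x_1+ix_2)^n$ has $L^p$ norm comparable to $n^{-m/(2p)}$. This gives $\|H_n\|_{p,q}\gtrsim n^{\frac m2(a-b)}$.

A spherical harmonic $u$ of degree $n$ restricts to each great circle as a trigonometric polynomial of degree at most $n$. By Bernstein's inequality it is Lipschitz with constant $n\|u\|_\infty$. So $|u|\ge\frac12\|u\|_\infty$ on a cap of radius $1/(2n)$, and $\|u\|_q\gtrsim n^{-db}\|u\|_\infty$. Therefore
$$\|H_n\|_{p,q}\gtrsim n^{-db}\|H_n\|_{p,\infty}=n^{-db}\|Z\|_{L^{p'}(\mathbb S^d)} .$$

By (8) and (9), $|Z(\theta)|\gtrsim(n/\theta)^{m/2}$ on a fixed proportion of every interval of length $2\pi/N$ in $[C/n,1]$, if $C$ is large. Hence
$$\|H_n\|_{p,q}\gtrsim n^{\frac m2-db}\,\big\|\theta^{-m/2}\big\|_{L^{p'}([C/n,1],\,\theta^md\theta)} .$$
The range $\theta\sim1$ gives the lower bound $n^{m/2-db}$, and duality gives $n^{da-(d+1)/2}$. The range $\theta\sim1/n$ gives $n^{d(a-b)-1}$. Thus $\|H_n\|_{p,q}\gtrsim n^\gamma$.

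On $[S,R]$ we have $p'=2d/m$ and $\gamma=\frac m2-db$. The same inequality then gives
$$\|H_n\|_{p,q}\gtrsim n^\gamma(\log n)^{m/(2d)} .$$
Duality gives this on $[S',R']$ as well. This completes the proof of Theorem 1. ∎

**Remark.** For $d\ge3$, condition (6) allows $q=q_0$. Summing Lemma 5 over $\rho$ then gives the restricted weak type bound $n^\gamma$ at $\mathcal Q$. By interpolation with $\mathcal C$ and duality, (i) also holds on the open segments $(\mathcal Q,\mathcal C)$ and $(\mathcal Q',\mathcal C)$, which are excluded in [KL].
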